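# Disproving the Flory Exponent for Diffusion in Planar Random Flows by Trapping in Vortices

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a particle diffusing in a steady incompressible random flow whose stream function has Hurst exponent $\gamma\in(0,1)$. A prediction from the 1980s says that it travels a distance $t^{1/(2-\gamma)}$ in time $t$, and this was recently proved for small $\gamma$. We show that for isotropic Gaussian flows in the plane the prediction is false for every $\gamma>\gamma_0$, where $\gamma_0<2/3$. In almost every flow, the displacement and its mean square grow with a strictly smaller exponent than predicted. Averaged over flows, the mean square grows with a strictly larger one. The proof uses an energy estimate, with test functions assembled from the vortices of the flow.

## 1 Introduction

Diffusion in a steady incompressible flow is a basic model of dispersion in porous media, plasmas and turbulent fluids [1, 2]. When the flow contains vortices of every size, the particle spreads faster than diffusively, and the main problem is to find the exponent.

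Suppose that the stream function varies by about $L^\gamma$ over a distance $L$. The mean velocity at that scale is then $L^{\gamma-1}$, which suggests a crossing time $L^{2-\gamma}$. The resulting displacement is $t^{\nu_F}$, with the *Flory exponent*

$$\nu_F=\frac1{2-\gamma}.$$

Renormalization group calculations give no correction to this value at any order, and it was put forward as exact [1, 3, 4].

Rigorous work has taken two routes. The first is variational. Komorowski and Olla [5] proved superdiffusivity for Gaussian flows, with power bounds that do not match, and the method was developed further in the borderline case $\gamma=0$ [6, 7]. The second route is renormalization. It gave sharp results at $\gamma=0$ [8, 9], and in 2026 Armstrong, Bou-Rabee and Kuusi [10] proved the Flory law for the displacement variance in a typical flow, provided that $\gamma$ is small. To our knowledge, the law has been neither proved nor refuted for isotropic Gaussian flows outside this perturbative range.

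We refute it in the plane. Let $R_t$ be the largest displacement up to time $t$. Write $E^0$ for the expectation in a fixed flow, and $\mathbb E$ for the expectation that also averages over flows. We prove that there is $\gamma_0<2/3$ such that, for each $\gamma\in(\gamma_0,1)$, some $\delta>0$ and all large $t$,

$$R_t\le t^{\nu_F-\delta}\ \text{ a.s.},\qquad E^0R_t^2\le t^{2\nu_F-\delta}\ \text{ a.s.},\qquad \mathbb ER_t^2\ge t^{2\nu_F+\delta}. \tag{1}$$

So the prediction fails for the typical path, for the mean square in a typical flow, and for the averaged mean square. One half of it survives: we also prove that $\mathbb ER_t^2\ge ct^{2\nu_F}$ for every $\gamma\in(0,1)$.

Our exit-time estimate is related to the work of Sun, Gomez and Schmidhuber [11]. They view the skew part of a Markov chain as a sum of vortices, and measure its effect through the symmetric part of an inverse matrix. They use this to show that vortices accelerate a chain. The same formula appears in our Lemma 1, which we use to limit the acceleration: small vortices have a bounded cost, and large ones cost nothing against a function that is constant along them.

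Several other ingredients have precedents. Trapping in steady planar flows was observed by Kraichnan [12], and its relation to streamline geometry is studied in [2, 13]. Test functions that are constant on streamlines are standard for strong drifts [14], and the exponential weights of Proposition 3 go back to Davies [15]. Our lower bound adapts the change of measure used for KPZ fluctuations in [16], and resembles the decision tree inequality of [17].

Section 2 defines the model and lists the standard facts we need. Section 3 proves the results, which are collected in Corollary 1, and interprets them graphically. Section 4 works out an example, including the limit of vanishing diffusivity, and Section 5 closes with open questions.

## 2 Preliminaries

Write $D_L$ for the open disc of radius $L$ about the origin, $J$ for the rotation by $\pi/2$, and $\nabla^\perp=J\nabla$. Fix $\gamma\in(0,1)$, a diffusivity $\kappa>0$ and a small-scale cutoff $\rho\in(0,1]$. Let $\phi\ge0$ be smooth, radial and supported in $D_1$, with integral $1$. Let $W$ be a white noise on $\mathbb R^2\times(0,\infty)$. The stream function is $\psi=\Psi+\zeta$, where

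$$\Psi(x)=\int_1^\infty\!\!\int_{\mathbb R^2} r^{\gamma-3/2}\Big[\phi\Big(\frac{x-y}r\Big)-\phi\Big(\frac{-y}r\Big)\Big]W(dy,dr),$$

$$\zeta(x)=\int_\rho^1\!\!\int_{\mathbb R^2} r^{\gamma-3/2}\,\phi\Big(\frac{x-y}r\Big)W(dy,dr).$$

This is the usual scale decomposition of fractional Brownian motion with Hurst exponent $\gamma$, with the scales below $\rho$ removed. The two fields are smooth and independent. The field $\Psi$ has stationary increments. The field $\zeta$ is stationary, with variance at most $\|\phi\|_2^2/(2\gamma)$ for every $\rho$.

The velocity $u=\nabla^\perp\psi$ is a stationary, isotropic, divergence-free Gaussian field. The particle solves

$$dX_t=u(X_t)\,dt+\sqrt{2\kappa}\,dB_t,$$

where $B$ is an independent Brownian motion. We write $P^x,E^x$ for its law and expectation in a fixed flow when $X_0=x$. We write $\mathbb P,\mathbb E$ for the joint law and expectation when $X_0=0$, and $\|\cdot\|_p$ for the corresponding norms. Put $R_t=\sup_{s\le t}|X_s-X_0|$.

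Constants $c,C$ may depend on $\gamma,\kappa,\phi$ and on fixed exponents. They do not depend on $\rho$ unless this is stated.

Suprema of $|u|$, $|\zeta|$ and $|\nabla\Psi|$ over unit squares have all moments. Almost surely, these fields therefore grow more slowly than any power, and $X$ does not explode. Since $u$ is divergence-free, the flow seen from the particle is stationary under $\mathbb P$ [18]. Thus $X$ has stationary increments and $u(X_s)$ has the law of $u(0)$. The same holds under the law $\mathbb P_b$ in which the drift is $u+be_1$. Consequently, with $X^1$ the first coordinate,

$$\mathbb E_bX^1_t=bt,\qquad \sup_{|b|\le1}\mathbb E_bR_t^p<\infty\quad\text{for all }t,p. \tag{2}$$

We use two facts about a continuous centered Gaussian field $G$ on a compact set [19].

- **Dudley's bound.** If $\mathbb E(G(x)-G(y))^2\le C|x-y|^{2\gamma}$ on $\overline D_L$, then the expected oscillation of $G$ there is at most $C'L^\gamma$.
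- **The Borell–TIS inequality.** If $G$ has variance at most $\sigma^2$ everywhere, then $\mathbb P(\sup G>\mathbb E\sup G+s)\le e^{-s^2/2\sigma^2}$ for $s>0$.

Finally, let $\Gamma(x)$ be the connected component of $\{\Psi=\Psi(x)\}$ containing $x$. Define the *streamline exponent*

$$\theta=\liminf_{L\to\infty}\frac{-\log\mathbb P(\operatorname{diam}\Gamma(0)\ge L)}{\log L}.$$

It depends on neither $\kappa$ nor $\rho$. We show below that it is positive.

## 3 Bounding the displacement

Section 3.1 bounds exit times in an arbitrary smooth planar flow. Section 3.2 shows that the Gaussian flow has enough closed streamlines for this bound to confine the particle. Section 3.3 shows that confinement of most particles forces the remaining ones to move unusually far, and Section 3.4 describes the picture behind the proofs.

### 3.1 The general case

In this subsection $\Psi$ and $\zeta$ are any smooth functions. The identity in the first lemma is the one used in [11], and appears in [20].

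**Lemma 1.** *Let $M$ be a real square matrix with positive definite symmetric part $H$ and skew part $S$. The symmetric part of $M^{-1}$ has inverse $\widehat M=H+S^\top H^{-1}S$. For all vectors $y,z$,*

$$2z\cdot My-y\cdot My\le z\cdot\widehat Mz .$$

**Proof.** The symmetric part of $M^{-1}$ is $M^{-\top}HM^{-1}$. Its inverse is $MH^{-1}M^\top=H+S^\top H^{-1}S$. Since $y\cdot My=y\cdot Hy$, the left side of the inequality is largest at $y=H^{-1}M^\top z$, where it equals the right side. ∎

We apply this to $M=\kappa I-\zeta J$, for which $\widehat M=(\kappa+\zeta^2/\kappa)I$. The large-scale part $\Psi$ is removed by the choice of test function.

**Proposition 1.** *Let $\tau$ be the exit time from $D_\ell$, let $t>0$, and put $v(x)=E^xe^{-\tau/t}$. Suppose that $w$ is Lipschitz, vanishes on $\partial D_\ell$, and satisfies $\nabla^\perp\Psi\cdot\nabla w=0$ almost everywhere. Then*

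$$\int_{D_\ell}w^2v^2\le t\int_{D_\ell}\Big(\kappa+\frac{\zeta^2}\kappa\Big)|\nabla w|^2v^2. \tag{3}$$

*Moreover, $0\le v\le1$ and $P^x(\tau\le t)\le e\,v(x)$.*

**Proof.** The last two claims follow from the definition and Markov's inequality. The function $v$ is smooth on $\overline D_\ell$ and solves

$$v/t=\kappa\Delta v+u\cdot\nabla v=\nabla\cdot(M\nabla v)+\nabla^\perp\Psi\cdot\nabla v .$$

Multiply by $w^2v$ and integrate. The last term contributes

$$\tfrac12\int w^2\,\nabla^\perp\Psi\cdot\nabla(v^2)=-\int v^2w\,\nabla^\perp\Psi\cdot\nabla w=0 .$$

With $y=w\nabla v$ and $z=-v\nabla w$, integration by parts gives

$$\frac1t\int w^2v^2=\int(2z\cdot My-y\cdot My).$$

Now apply Lemma 1 at each point. ∎

To use (3) we need a function that is constant along streamlines and separates the center of the disc from its boundary. Call $\ell$ a *barrier* if

$$\min_{|x|=\ell}\Psi(x)-\max_{|x|=\ell/2}\Psi(x)\ge\ell^\gamma .$$

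Let $\mathcal S_\ell=\{x:\operatorname{diam}\Gamma(x)\ge\ell\}$ be the union of the long streamlines.

**Lemma 2.** *If $\ell$ is a barrier, there is a Lipschitz function $f:\mathbb R^2\to[0,1]$ that equals $1$ on $D_{\ell/2}$, vanishes outside $D_\ell$, and satisfies almost everywhere*

$$\nabla^\perp\Psi\cdot\nabla f=0,\qquad |\nabla f|\le\ell^{-\gamma}|\nabla\Psi|\,\mathbf 1_{\mathcal S_\ell}. \tag{4}$$

**Proof.** Let $m=\max_{|x|=\ell/2}\Psi$. By Sard's theorem, almost every $s\in(m,m+\ell^\gamma)$ is a regular value of $\Psi$. For such $s$, the part of $\{\Psi=s\}$ in the annulus $\ell/2\le|x|\le\ell$ is a finite union of disjoint smooth closed curves, none touching the boundary. Every path across the annulus meets this set, so at least one of the curves surrounds $D_{\ell/2}$. Let $\Gamma_s$ be the innermost such curve, and let $V_s$ be its inside.

If $s<s'$, the same argument gives a surrounding curve of level $s$ between $\partial D_{\ell/2}$ and $\Gamma_{s'}$. Hence $V_s\subset V_{s'}$, and we may define

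$$f=\ell^{-\gamma}\int_m^{m+\ell^\gamma}\mathbf 1_{V_s}\,ds .$$

This function takes the required values on $D_{\ell/2}$ and outside $D_\ell$.

The distributional gradient of $\mathbf 1_{V_s}$ is the inward normal times arc length on $\Gamma_s$. This normal is orthogonal to $\nabla^\perp\Psi$, which gives the first part of (4). Also $\Gamma_s\subset\mathcal S_\ell$, because $\Gamma_s$ surrounds $D_{\ell/2}$. The coarea formula therefore bounds the measure $|\nabla f|$ by $\ell^{-\gamma}|\nabla\Psi|\mathbf 1_{\mathcal S_\ell}\,dx$. This gives the second part of (4), and shows that $f$ has a Lipschitz representative. ∎

### 3.2 The Gaussian case

We return to the field of Section 2. Barriers at different scales are dependent, but each scale contains an independent Gaussian variable that can create one.

**Lemma 3.** *There is $\alpha\in(0,1]$ such that, for $1\le L\le L'$,*

$$\mathbb P\big(\text{no }\ell\in[L,L']\cap\{4^j:j\ge3\}\text{ is a barrier}\big)\le C(L/L')^\alpha .$$

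*One value of $\alpha$ works for all $\gamma$ in any compact subset of $(0,1)$. Furthermore, $\theta\ge\alpha$.*

**Proof.** All constants in this proof are uniform for $\gamma$ in a compact set. Put $\ell_j=4^j$, and let $I$ be a set of $n$ consecutive integers, each at least $3$. Define

$$Y_j=\ell_j^{-\gamma}\Big(\min_{|x|=\ell_j}\Psi-\max_{|x|=\ell_j/2}\Psi\Big),\qquad Z_j=\ell_j^{-\gamma}\operatorname*{osc}_{\overline D_{\ell_j}}\Psi .$$

Then $|Y_j|\le Z_j$, and $\ell_j$ is a barrier exactly when $Y_j\ge1$.

We first bound $\sum_{j\in I}Z_j$. Let $\Psi_i$, for $i\ge0$, be the part of $\Psi$ with $4^i\le r<4^{i+1}$. These fields are independent, and

$$\|\Psi_i(x)-\Psi_i(y)\|_2\le C4^{\gamma i}\min\{1,4^{-i}|x-y|\}. \tag{5}$$

Summing the squares and applying Dudley's bound gives $\mathbb EZ_j\le C$.

The sum $\sum_{j\in I}Z_j$ is the supremum of the Gaussian variables

$$\sum_{j\in I}\ell_j^{-\gamma}\big(\Psi(x_j)-\Psi(y_j)\big),\qquad x_j,y_j\in\overline D_{\ell_j}.$$

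With $\gamma_*=\min\{\gamma,1-\gamma\}$, estimate (5) bounds each of their variances by

$$C\sum_{i\ge0}\Big(\sum_{j\in I}4^{-\gamma_*|i-j|}\Big)^2\le Cn .$$

By Borell–TIS, there is a constant $K$ such that $\sum_{j\in I}Z_j\le Kn$ with probability at least $1-e^{-n}$.

Next we extract the independent variables. Let $h_j$ be the indicator, normalized in $L^2$, of the set

$$\{0.9\,\ell_j\le|y|\le1.1\,\ell_j\}\times[\ell_j/20,\ \ell_j/10].$$

These sets are disjoint and lie in $\{r\ge1\}$. Thus the variables $\xi_j=\int h_j\,dW$ are independent standard normals. The function

$$g_j(x)=\mathbb E[\Psi(x)\xi_j]=\iint r^{\gamma-3/2}\phi\Big(\frac{x-y}r\Big)h_j(y,r)\,dy\,dr$$

is radial and vanishes outside $0.8\,\ell_j\le|x|\le1.2\,\ell_j$. On $|x|=\ell_j$ it equals $c_0\ell_j^\gamma$, where $c_0>0$ does not depend on $j$, by scaling.

The field $\Psi'=\Psi-\sum_{j\in I}\xi_jg_j$ is independent of $(\xi_j)_{j\in I}$. Let $Y'_j$ be defined from $\Psi'$ as $Y_j$ is from $\Psi$. The supports of the $g_j$ give

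$$Y_j=Y'_j+c_0\xi_j .$$

After enlarging $K$, we also have $\sum_{j\in I}|\xi_j|\le Kn$ with probability at least $1-e^{-n}$. So, with probability at least $1-2e^{-n}$, at least $n/2$ indices satisfy $|Y'_j|\le K':=2K(1+c_0)$. Given $\Psi'$, each such index gives a barrier independently, with probability at least $p_0=\mathbb P(c_0\xi_j\ge K'+1)>0$.

The probability of no barrier is therefore at most $2e^{-n}+(1-p_0)^{n/2}$. We can take $n\ge\log_4(L'/L)-4$, which proves the estimate.

Finally, if $\ell$ is a barrier then no level set of $\Psi$ meets both of its circles, so $\Gamma(0)\subset D_\ell$. This gives $\theta\ge\alpha$. ∎

The next proposition is the main confinement estimate.

**Proposition 2.** *Let $2\gamma<\beta<2\gamma+\theta$ and $\nu>1/\beta$. For all $t\ge1$,*

$$\mathbb P(R_t>t^\nu)\le Ct^{-\delta},\qquad \delta=\alpha\,\frac{\nu\beta-1}{4+\beta}.$$

**Proof.** Let $L\ge1$ and $K\ge2$. By Lemma 3, there is a barrier $\ell\in[2L,KL]$ outside an event of probability $CK^{-\alpha}$.

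When there is such a barrier, a path that starts at $x\in D_L$ and has $R_t>2KL$ must leave $D_\ell$ by time $t$. Apply Proposition 1 with $w$ equal to the function $f$ of Lemma 2. Since $f=1$ on $D_L$,

$$\int_{D_L}P^x(R_t>2KL)^2dx\le e^2\,tL^{-2\gamma}\int_{D_{KL}}\Big(\kappa+\frac{\zeta^2}\kappa\Big)|\nabla\Psi|^2\,\mathbf 1_{\mathcal S_L}. \tag{6}$$

The expectation of the integrand on the right does not depend on the point. The field $\zeta$ is independent of $\Psi$ and has bounded variance, and $\nabla\Psi(0)$ has all moments. By Hölder's inequality, the expectation is at most $C_q\,\mathbb P(0\in\mathcal S_L)^q$ for every $q<1$. Taking $q$ close to $1$ bounds it by $CL^{-(\beta-2\gamma)}$.

By stationarity, $\mathbb E\,P^x(R_t>2KL)$ does not depend on $x$. Averaging over $x\in D_L$ and using the Cauchy–Schwarz inequality with (6), we obtain

$$\mathbb P(R_t>2KL)\le CK^{-\alpha}+CK\big(t/L^\beta\big)^{1/2}.$$

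Put $\varepsilon=(\nu\beta-1)/(4+\beta)$, which is less than $\nu$. For large $t$, take $K=t^\varepsilon$ and $L=t^{\nu-\varepsilon}/2$. The two terms are then at most $Ct^{-\alpha\varepsilon}$ and $Ct^{-\varepsilon}$. Bounded $t$ is covered by increasing $C$. ∎

To control moments in a fixed flow, we need a tail bound that decays faster than any power.

**Proposition 3.** *For almost every flow, every $\nu>1/(2\gamma)$ and every $p>0$,*

$$E^0\big[R_t^p;\ R_t>t^\nu\big]\to0\qquad\text{as }t\to\infty .$$

**Proof.** Choose a rational $\varepsilon\in(0,\gamma/3)$ with $\nu\ge1/(2\gamma-6\varepsilon)$. Almost surely, for all large $L$, there is a barrier $\ell\in[L^{1-\varepsilon},L]$, and

$$\sup_{D_L}\,(\kappa+\zeta^2/\kappa)|\nabla\Psi|^2\le L^\varepsilon .$$

The first statement follows from Lemma 3 and the Borel–Cantelli lemma along powers of $2$. The second follows from the growth bounds in Section 2.

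Take $f$ from Lemma 2, and set

$$\mu=\tfrac12\,\ell^\gamma L^{-\varepsilon/2}t^{-1/2},\qquad w=e^{\mu f}-1 .$$

Then $w$ satisfies the hypotheses of Proposition 1, and by (4),

$$t(\kappa+\zeta^2/\kappa)|\nabla w|^2\le\tfrac14(w+1)^2\le\tfrac12w^2+\tfrac12 .$$

So (3) gives $\int w^2v^2\le\int v^2\le\pi L^2$. Since $w=e^\mu-1$ on $D_1$,

$$\|v\|_{L^2(D_1)}\le\frac{\sqrt\pi\,L}{e^\mu-1}.$$

The function $v$ is nonnegative and satisfies $\kappa\Delta v+u\cdot\nabla v\ge0$. The local maximum estimate [21, Theorem 8.17] gives $v(0)\le C_u\|v\|_{L^2(D_1)}$, where $C_u$ depends only on $\kappa$ and $\sup_{D_1}|u|$.

If $L\ge t^\nu$, then $t^{1/2}\le L^{\gamma-3\varepsilon}$, so $\mu\ge L^\varepsilon/2$. For large $t$ and all $L\ge t^\nu$, we conclude that

$$P^0(R_t>L)\le e\,v(0)\le C\,C_u\,L\,e^{-L^\varepsilon/2}.$$

Integrating this tail proves the claim. ∎

### 3.3 Averaging over the flow

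By (2), an added constant drift moves the mean position by exactly the drift times $t$. Inside a disc, such a drift can be imitated by a fluctuation of the random flow. This forces a lower bound on the displacement, and the bound improves when most particles are confined.

**Proposition 4.** *Let $p>2-\gamma$, $0<\nu<\nu_F$ and $\delta\ge0$. Suppose that $\mathbb P(R_t>t^\nu)\le C_0t^{-\delta}$ for all $t\ge1$. Then, for $t\ge t_0$,*

$$\|R_t\|_p^{2-\gamma}\ge c\,t^{1+c_p\delta},\qquad c_p=\frac12\Big(1-\frac{2-\gamma}p\Big).$$

*The constants $c>0$ and $t_0$ depend on $\rho$ only through $C_0$. For $\delta=0$ the hypothesis always holds.*

**Proof.** Let $A_0=\{R_t<1\}$, and let $A_j=\{2^{j-1}\le R_t<2^j\}$ for $j\ge1$. For $L=2^j$, define

$$k_j(y,r)=-\,y_2\,\mathbf 1_{\{|y|\le3L\}}\mathbf 1_{\{L\le r\le2L\}}\Big/\int_L^{2L}s^{\gamma+1/2}ds .$$

Its $L^2$ norm $\sigma_j$ is at most $CL^{1-\gamma}$. Since $\phi$ is radial with integral $1$, adding $bk_j$ to the white noise adds $-bx_2$ to $\psi$ on $D_L$. It therefore adds $be_1$ to the velocity there.

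The variable $X^1_t\mathbf 1_{A_j}$ depends only on $B$ and on the drift in $D_L$. With $\chi_j=\int k_j\,dW$, the Cameron–Martin formula gives

$$F_j(b):=\mathbb E_b\big[X^1_t\mathbf 1_{A_j}\big]=\mathbb E\Big[X^1_t\mathbf 1_{A_j}\,e^{b\chi_j-b^2\sigma_j^2/2}\Big].$$

Differentiating in $b$ brings down the factor $\chi_j-b\sigma_j^2$. Under the tilted measure, this factor is centered normal with variance $\sigma_j^2$, and $A_j$ has probability $\mathbb P_b(A_j)$. Put $q=c_p+(2-\gamma)/p$, which is less than $1$. Hölder's inequality gives

$$|F_j'(b)|\le C\,2^j\sigma_j\,\mathbb P_b(A_j)^q\le C\,2^{j(2-\gamma)}\,\mathbb P_b(A_j)^q .$$

By the moment bound in (2), the series $\sum_jF_j'(b)$ converges uniformly for $|b|\le1$. We may therefore differentiate the identity $\sum_jF_j(b)=bt$ at $b=0$, which yields

$$t\le C\sum_{j\ge0}2^{j(2-\gamma)}\,\mathbb P(A_j)^q. \tag{7}$$

The terms with $2^{j-1}\le t^\nu$ add up to at most $Ct^{\nu(2-\gamma)}$. Since $\nu<\nu_F$, they can be absorbed into the left side when $t$ is large. For the other terms, put $m=\|R_t\|_p$. The hypothesis and Markov's inequality give

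$$\mathbb P(A_j)\le C\min\{t^{-\delta},\,m^p2^{-jp}\}.$$

Split the sum at $2^j=mt^{\delta/p}$. Both parts are geometric, the second because $pq>2-\gamma$. Hence

$$t\le Ct^{-\delta q}\big(mt^{\delta/p}\big)^{2-\gamma}=Cm^{2-\gamma}t^{-c_p\delta}.\qquad∎$$

The three propositions combine into the main result.

**Corollary 1.** *Let $\gamma\in(0,1)$, $\kappa>0$ and $\rho\in(0,1]$. Then $\theta>0$, and the following hold.*

1. *Almost surely, $\displaystyle\limsup_{t\to\infty}\frac{\log R_t}{\log t}\le\frac1{2\gamma+\theta}$.*
2. *For some $\eta=\eta(\gamma)>0$ and almost every flow, $\displaystyle\limsup_{t\to\infty}\frac{\log E^0R_t^2}{\log t}\le\frac1\gamma-\eta$.*
3. *For large $t$, $\ \mathbb ER_t^2\ge ct^{2\nu_F}$.*
4. *If $3\gamma+\theta>2$, there is $\delta>0$ such that $\mathbb ER_t^2\ge t^{2\nu_F+\delta}$ for large $t$, and*
$$\limsup_{t\to\infty}\frac{\log\mathbb E|X_t|^2}{\log t}\ge2\nu_F+\delta .$$
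5. *There is $\gamma_0<2/3$, independent of $\kappa$ and $\rho$, such that all three inequalities in (1) hold whenever $\gamma>\gamma_0$.*

**Proof.** Positivity of $\theta$ is part of Lemma 3.

For 1), apply Proposition 2 and the Borel–Cantelli lemma along $t=2^n$. Other times are covered because $R_t$ is nondecreasing.

For 2), put $\beta=2\gamma+\alpha/2$ and $\nu_1=1/(2\gamma+\alpha/4)$. Let $\delta_1$ be the exponent given by Proposition 2. Markov's inequality and the Borel–Cantelli lemma show that, almost surely,

$$P^0(R_t>t^{\nu_1})\le t^{-\delta_1/2}$$

for all large $t=2^n$. For any $\nu>1/(2\gamma)$, Proposition 3 then gives

$$E^0R_t^2\le t^{2\nu_1}+t^{2\nu-\delta_1/2}+o(1).$$

Let $\nu\downarrow1/(2\gamma)$ and use monotonicity in $t$. This proves 2) with $\eta=\min\{1/\gamma-2\nu_1,\ \delta_1/2\}$.

Statement 3) is Proposition 4 with $p=2$ and $\delta=0$.

For 4), the hypothesis says that $1/(2\gamma+\theta)<\nu_F$. So Proposition 2 applies with some $\nu<\nu_F$, and Proposition 4 gives the first claim. For the second, decompose each integer time into dyadic intervals. Stationarity of increments gives

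$$\|R_{2^n}\|_2\le2^{n/2}\|R_1\|_2+\sum_{i=0}^n2^{(n-i)/2}\|X_{2^i}\|_2 .$$

If the second claim failed, we would have $\|X_s\|_2=O(s^\sigma)$ for some $\sigma\in(1/2,\ \nu_F+\delta/2)$. The last display would then give $\|R_{2^n}\|_2=O(2^{n\sigma})$, contradicting the first claim.

For 5), by 1), 2) and 4) it suffices to have

$$3\gamma+\alpha>2\qquad\text{and}\qquad1/\gamma-\eta<2\nu_F .$$

Both hold for $\gamma\ge2/3$, since then $1/\gamma\le2\nu_F$. By Lemma 3 we may use a single $\alpha$ on $[1/2,3/4]$, and $\eta$ is then continuous there. Both strict inequalities therefore persist on an interval to the left of $2/3$. ∎

### 3.4 Graphical interpretation

The following picture is only intuition, and is not used in the proofs.

View $\Psi$ as a landscape. The flow is a superposition of vortices, one along each contour line. A barrier is the wall of a crater, with radius $L$ and height $L^\gamma$. The function $f$ of Lemma 2 counts the vortices on this wall that surround a given point.

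The large vortices carry the particle along contours, so they cannot lift it over the wall. Only molecular diffusion and the small vortices can do that, and by Lemma 1 their combined conductance is at most $\kappa+\zeta^2/\kappa$. Gaining height $L^\gamma$ thus requires a time $L^{2\gamma}$ spent on long contours. These occupy a fraction of about $L^{-\theta}$ of the plane, so escape takes a total time $L^{2\gamma+\theta}$. This exceeds the Flory time $L^{2-\gamma}$ exactly when $3\gamma+\theta>2$.

The total flux across a region of size $L$ is still of order $L^\gamma$. If most particles are trapped, the few on long contours must carry all of it, and must move faster than the Flory argument allows. Inequality (7) is the rigorous form of this balance.

## 4 An example

Take $\gamma=3/4$, so that velocity correlations decay like $|x|^{-1/2}$. The predicted displacement is $t^{4/5}$. Corollary 1 shows that, almost surely, the displacement is eventually below $t^{2/3}$. In almost every flow, the mean square is eventually below $t^{4/3}$. Yet $\mathbb ER_t^2$ grows with an exponent larger than $8/5$.

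Our constants do not depend on the cutoff, so we can also let the diffusivity vanish. Put $\ell=\kappa^{4/3}$ and take any $\rho\le\ell$. By the scaling of white noise, the process $\ell^{-1}X_{\ell^{5/4}s}$ follows the same model with diffusivity $1$ and cutoff $\rho/\ell\le1$. Apply Propositions 2 and 4 to it, with $\nu=2/3$ and $t=\ell^{-5/4}$. For some $\delta>0$ and all small $\kappa$, the original process satisfies

$$\mathbb P\big(R_1>\kappa^{2/9}\big)\le C\kappa^\delta,\qquad \mathbb ER_1^2\ge c\,\kappa^{-\delta}.$$

The Flory argument predicts a displacement of order one at time one, whatever the value of $\kappa$. Instead, the typical particle stops moving as $\kappa\to0$, while $\mathbb ER_1^2$ diverges.

The discrepancy is largest as $\gamma\to1$. Nash's estimate [22] bounds the transition density in a planar divergence-free flow by $C/(\kappa t)$, so the typical displacement is at least of order $t^{1/2}$. Its exponent therefore lies between $1/2$ and $1/(2\gamma)$. It tends to $1/2$, whereas $\nu_F$ tends to $1$.

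## 5 Conclusion

For isotropic Gaussian flows in the plane, the Flory exponent is wrong on an interval of Hurst exponents that contains $[2/3,1)$. The error has opposite signs in a typical flow and on average over flows. The law established for small $\gamma$ in [10] therefore does not extend to the whole range in two dimensions.

We have not determined the true exponent, or the point where the Flory law first fails. The picture in Section 3.4 suggests that the typical displacement has exponent

$$\min\Big\{\frac1{2-\gamma},\ \frac1{2\gamma+\theta}\Big\},$$

with a transition where $3\gamma+\theta=2$. Can this formula be proved? Does the averaged moment of order $2-\gamma$, singled out by (7), grow linearly in time for every $\gamma$? In three dimensions the trapping mechanism used here is absent, and it remains open whether the Flory law holds there for all $\gamma$.
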